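# Cutoff for the Ising model with bounded susceptibility, and a conjecture of Peres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for a ferromagnetic Ising model has cutoff, with a window of constant size, whenever its susceptibility and its local fields are bounded. No assumption is made on the geometry or the degrees of the graph. This gives cutoff on all graphs up to the tree uniqueness threshold. It also proves the conjecture of Peres that the Ising Glauber dynamics on transitive graphs has cutoff whenever it mixes in $O(n\log n)$ steps.

## 1. Introduction

Let $V$ be a set of $n$ sites, $J$ a symmetric nonnegative $V\times V$ matrix with zero diagonal, and $h\in\mathbb R^V$. The Ising measure on $\Omega=\{\pm1\}^V$ is
$$\pi(x)\propto\exp\big(\tfrac12x^\top Jx+h\cdot x\big).$$
Write $\sigma_v(x)=x_v$, and $\langle\cdot\rangle$ for expectation in the model with $h=0$. The *susceptibility* is $\chi=\max_i\sum_j\langle\sigma_i\sigma_j\rangle$.

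In the Glauber dynamics $(P_t)$, each spin is resampled at rate one from its conditional law. Let $t_{\rm rel}$ be the inverse spectral gap, and put
$$t_x(\varepsilon)=\inf\{t:\|P_t(x,\cdot)-\pi\|_{\rm TV}\le\varepsilon\},\qquad t_{\rm mix}(\varepsilon)=\max_xt_x(\varepsilon),\qquad t_{\rm mix}=t_{\rm mix}(1/4).$$
A sequence of chains has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$.

Peres conjectured that on any sequence of transitive graphs, $t_{\rm mix}=O(\log n)$ implies cutoff ([LLP, Conjecture 1]; see also [LS4]).

### Previous results

- Levin, Luczak and Peres [LLP] proved cutoff on the complete graph above the critical temperature.
- Lubetzky and Sly proved it on lattices and other graphs of subexponential growth under strong mixing assumptions [LS1, LS2], and on tori for all $\beta<\beta_c$ [LS3].
- On general graphs of maximum degree $d$, they proved it for $\beta<\kappa_0/d$, where $\kappa_0$ is a small absolute constant [LS4].
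- Pedrotti and Salez [PS] obtained a constant window under positive Bakry–Émery curvature, which holds at sufficiently high temperature.

On general graphs these results are perturbative, whereas $t_{\rm mix}=O(\log n)$ holds whenever $(d-1)\tanh\beta<1$ [MS].

### New results

For $K\ge1$, consider the hypothesis
$$\max_v\Big(|h_v|+\sum_jJ_{vj}\Big)\le K\qquad\text{and}\qquad\chi\le K.\tag{H}$$
Let $x^{v\pm}$ be $x$ with its spin at $v$ set to $\pm1$. Put $\nabla_vf(x)=f(x^{v+})-f(x^{v-})$ and $|\nabla f|^2=\sum_v(\nabla_vf)^2$.

**Theorem 1.** *Under (H), there are $c,C>0$ depending only on $K$ such that:*

*(a) $|\nabla P_tf|^2(x)\le Ce^{-ct}\|f\|_\infty^2$ for all $f$, $x$ and $t\ge1$;*

*(b) $t_x(\varepsilon)-t_x(1-\varepsilon)\le C\log(1/\varepsilon)$ for all $x$ and $\varepsilon\in(0,\frac12)$;*

*(c) $c\log n-C\le t_{\rm mix}\le C\log n+C$.*

*Hence every sequence of models satisfying (H), with $K$ fixed and $n\to\infty$, has cutoff with an $O(1)$ window.*

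Call $J$ *transitive* if it is invariant under a transitive group of permutations of $V$.

**Theorem 2.** *For any sequence of transitive models with $h=0$ and $n\to\infty$, the following are equivalent.*

1. *$t_{\rm mix}=O(\log n)$.*
2. *$t_{\rm rel}=O(1)$.*
3. *(H) holds for some fixed $K$.*
4. *For some fixed $C$, $t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)\le C\log(1/\varepsilon)$ for all $\varepsilon\in(0,\frac12)$.*

*Each of them implies cutoff. In particular, Peres's conjecture holds.*

The degrees and temperatures in Theorem 2 may vary arbitrarily with $n$. Under (H), the discrete-time dynamics has holding probabilities bounded below, so cutoff transfers to it by [CS].

**Corollary 3.** *Let $J$ be $\beta$ times the adjacency matrix of a graph $G_n$ on $n$ vertices, and let the fields be uniformly bounded. There is cutoff with an $O(1)$ window in each of the following cases.*

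- *$G_n$ has maximum degree at most $d\ge3$, and $(d-1)\tanh\beta\le1-\delta$ for a fixed $\delta>0$.*
- *The $G_n$ are subgraphs of a fixed infinite, locally finite transitive graph, and $\beta<\beta_c$ is fixed. Boundary conditions are arbitrary.*

*Proof.* In the first case $\beta d\le2$, and Fisher's self-avoiding walk bound [F] gives $\chi\le1+2/\delta$. In the second, $\chi$ is bounded by [DT] and Griffiths' inequality, and boundary conditions are bounded fields. ∎

The first range is sharp: beyond it, mixing on random regular graphs is exponentially slow (see [MS]). Unlike [LS3, LS4], we do not identify the location of the cutoff beyond its order.

### Method

Salez [S] showed that the spectral gap of a monotone chain equals its optimal Ollivier curvature, using weighted path metrics on the Hasse diagram. That theorem does not control the distortion of the metrics. We need a dimension-free passage from equilibrium information to contraction from all initial states.

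We join the all-minus state to the all-plus state by a random increasing path adapted to the Ising measures in a uniform field (§3). Started from these measures, the dynamics quickly becomes locally comparable to equilibrium. Transporting the path by the dynamics, we deduce that the disagreement set of the grand coupling is sparse (§4). This implies that each initial spin is very likely to be forgotten entirely (§5), which gives the gradient bound and cutoff (§6).

## 2. Preliminaries

Until §7 we assume (H). Constants $c,C>0$ depend only on $K$ and on any subscripts.

For a function on $\Omega$, $\|\cdot\|_p$ is the $L^p(\pi)$ norm; for a random variable it is the usual $L^p$ norm. For a nonnegative matrix, $\|\cdot\|$ is the largest of its row and column sums. This norm is submultiplicative and dominates the $\ell^2$ operator norm.

Let $M=\sum_v\sigma_v$ and $p_v(x)=\frac12\big(1+\tanh(h_v+(Jx)_v)\big)$, so that $0\le\nabla_ip_v\le J_{vi}$. The generator and Dirichlet form are
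$$Lf=\sum_v\big(p_v-\mathbf 1_{\{x_v=1\}}\big)\nabla_vf,\qquad \mathcal E(f,g)=\sum_v\pi\big[p_v(1-p_v)\nabla_vf\,\nabla_vg\big].$$
Let $x^v$ be $x$ with spin $v$ flipped. The rate $c_v(x)$ of this flip lies in $[c_*,1]$ for some $c_*=c_*(K)>0$. We will use the standard identity
$$\operatorname{Var}_{P_t(x,\cdot)}(f)=\int_0^tP_s\Big[\sum_vc_v(\nabla_vP_{t-s}f)^2\Big](x)\,ds.\tag{1}$$

Besides the FKG and Griffiths inequalities, we use two published results.

**Ding–Song–Sun [DSS].** Under arbitrary external fields and pinnings, changing a pinned spin $\sigma_i$ from $-1$ to $+1$ increases the mean of $\sigma_j$ by at most $2\langle\sigma_i\sigma_j\rangle$. In particular, $0\le\operatorname{Cov}(\sigma_i,\sigma_j)\le\langle\sigma_i\sigma_j\rangle$ under arbitrary fields.

**Bauerschmidt–Dagallier [BD].** Under (H), $\pi$ satisfies a log-Sobolev inequality with a constant depending only on $K$. So the dynamics is hypercontractive: for $1<q<p<\infty$ there is $\tau=\tau(K,p,q)$ with $\|P_\tau f\|_p\le\|f\|_q$.

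The rest of this section uses only the first inequality in (H).

### 2.1 A monotone coupling that reads few spins

We implement updates by a version of the two-coin algorithm [GŁR]. An update at $v$ draws i.i.d. pairs $(s_r,R_r)$, $r\ge1$. The sign $s_r$ equals $\pm1$ with probability proportional to $e^{\pm h_v}$. Independently, $R_r$ contains each site $j$ independently with probability $1-e^{-2J_{vj}}$. The new spin is $s_r$, for the first $r$ such that $x\equiv s_r$ on $R_r$.

A round returns $s$ with probability proportional to $e^{s(h_v+(Jx)_v)}$, so this is the heat-bath update. It is monotone in $x$, because raising $x$ can only help a plus round and hinder a minus round.

The procedure stops at the latest at the first empty $R_r$, and each $R_r$ is empty with probability at least $e^{-2K}$. Let the *read set* $R$ be the union of the $R_r$ before the first empty one. Summing over the round in which $j$ appears gives
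$$\mathbb E(1+|R|)^k\le C_k,\qquad \mathbb E\big[(1+|R|)^k;\,j\in R\big]\le C_kJ_{vj}.\tag{2}$$

The updates during $(s,t]$ compose to a random increasing map $\Phi_{s,t}:\Omega\to\Omega$. Define the *cone* $\mathcal C_{s,t}(v)$ by starting from $\{v\}$, going backwards from time $t$ to time $s$, and adding the read set of each update at a site of the current set. Then $\Phi_{s,t}(x)_v$ depends only on the spins of $x$ in $\mathcal C_{s,t}(v)$. We omit the index $s$ when $s=0$.

For a given time interval, join each site to all the sites of its cone. Let $N_v$ be the size of the ball of radius $3$ about $v$ in this undirected graph. For the interval $(0,t]$, put
$$H_{t,k}(v,j)=\mathbb E\big[N_v^k;\ j\in\mathcal C_t(v)\big].$$

**Lemma 4.** *There is $\kappa=\kappa(K)$ such that $\|N_v\|_k\le C_ke^{\kappa t}$ for $k\ge1$, and $\|H_{t,k}\|\le C_ke^{(k+1)\kappa t}$ for $k\ge0$.*

*Proof.* Both claims follow once the size of every ball of radius $4$ has $L^k$ norm at most $C_ke^{\kappa t}$.

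View an update at $v$ as the hyperedge $\{v\}\cup R$. In a time slab of length $\tau$ the hyperedges form a Poisson process, and $\mathbb E\sum_{e\ni i}|e|^k\le C_k\tau$ by (2). Fix $\tau$ with $C_1\tau\le\frac12$. The connected component of a site in a slab is then dominated by a branching process whose offspring laws have mean at most $\frac12$ and uniformly bounded moments. Its total size has mean at most $2$ and $k$th moment at most $C_k$.

Cut $(0,t]$ into $\lceil t/\tau\rceil$ slabs. To *close* a set in a slab, add all components of that slab which meet it. The ball of radius $4$ about $v$ lies in the set obtained from $\{v\}$ by $8\lceil t/\tau\rceil$ closures, sweeping backwards and forwards through the slabs four times.

Reveal hyperedges only when they meet the current set. Revealed hyperedges lie inside that set, and unrevealed ones are dominated by a fresh Poisson process. So the successive sizes are dominated by a branching process $(Z_l)$ with offspring means at most $2$ and bounded moments. For $k\ge2$, the Marcinkiewicz–Zygmund inequality gives
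$$\|Z_{l+1}\|_k\le2\|Z_l\|_k+C_k\|Z_l\|_k^{1/2}\le3\|Z_l\|_k+C_k^2.$$
Hence $\|Z_l\|_k\le C_k3^l$. ∎

Fix a time interval. Call a random variable *$v$-local* if it is unchanged when the updates at sites outside $\mathcal C(v)$ are altered. Both $\mathcal C(v)$ and the function $x\mapsto\Phi(x)_v$ are $v$-local. Write $w\sim v$ if $\mathcal C(w)\cap\mathcal C(v)\ne\emptyset$.

**Lemma 5.** *Let $\xi_w\ge0$ be bounded and $w$-local, and let $Y=\sum_w\xi_w$. For each $v$ there is a copy $Y'$ of $Y$, independent of all $v$-local variables, with $\sum_{w\not\sim v}\xi_w\le Y'$. Moreover, for integers $k\ge2$,*
$$\|Y\|_k\le2^k\,\mathbb EY+2\Big(\sum_v\mathbb E\Big[\xi_v\Big(\sum_{w\sim v}\xi_w\Big)^{k-1}\Big]\Big)^{1/k}.\tag{3}$$

*Proof.* Resample the updates at the sites of $\mathcal C(v)$, and let $Y'$ be the new value of $Y$. This does not change $\xi_w$ for $w\not\sim v$. The event $\{\mathcal C(v)=A\}$ depends only on the updates in $A$. Hence, given $\mathcal C(v)$ and its original updates, the new family of updates has the unconditioned law. This proves the first claim.

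Now write $Y^k=\sum_v\xi_vY^{k-1}$ and use $Y\le Y'+\sum_{w\sim v}\xi_w$. This gives
$$\mathbb EY^k\le2^{k-1}\,\mathbb EY\,\|Y\|_k^{k-1}+2^{k-1}\sum_v\mathbb E\Big[\xi_v\Big(\sum_{w\sim v}\xi_w\Big)^{k-1}\Big].$$
One of the two terms is at least $\frac12\mathbb EY^k$, which yields (3). ∎

### 2.2 Transporting weighted paths

An *edge* $(x,j)$, where $x_j=-1$, goes from $x$ to $x^{j+}$. Given functions $\varphi_j\ge0$ on $\Omega$, give this edge the weight $\varphi_j(x)$. For $x\le y$, let $d_\varphi(x,y)$ be the least weight of an increasing path from $x$ to $y$.

Put $W=\sum_{k\ge0}(J/2K)^k$. Then $W\ge I$, $\|W\|\le2$ and $JW\le2KW$, where matrix inequalities are entrywise.

**Lemma 6.** *For $q>1$ and every edge $(x,i)$,*
$$\mathbb E\,d_\varphi\big(\Phi_t(x),\Phi_t(x^{i+})\big)\le e^{C_qt}\sum_jW(i,j)\,\big(P_t(\varphi_j^q)(x)\big)^{1/q}.$$

*Proof.* We maintain an increasing path between the two configurations. An update at $v$ acts on an edge $(y,j)$ of the path as follows. If $v=j$, the edge collapses. Otherwise its image is again an edge in direction $j$, unless the two endpoints receive different spins at $v$. This has probability at most $J_{vj}$, and in that case we replace the edge by the two edges $(y^{v-},v)$ and $(y^{v+},j)$.

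Let $Q_t(x,i)$ be the expected weight at time $t$ of the path grown from $(x,i)$, and set $Q_t(x,i)=0$ if $x_i=1$. Conditioning on the first update gives
$$\partial_tQ_t(x,i)\le LQ_t(\cdot,i)(x)+\sum_vJ_{iv}\big[Q_t(x^{v-},v)+Q_t(x^{v+},i)\big].\tag{4}$$
The operator on the right has nonnegative off-diagonal coefficients, so the comparison principle applies.

By continuity, assume all $\varphi_j>0$. Fix $j$, and let $u=(P_t(\varphi_j^q))^{1/q}$ and $r_v=u(x^v)/u(x)$. Then
$$\partial_tu-Lu=u\sum_vc_v\,\zeta(r_v),\qquad \zeta(r)=\frac{r^q-1}{q}-(r-1)\ge0.$$
Since $\zeta$ is superlinear, there is $\lambda=C_q$ such that $3K(1+r)\le\lambda+c_*\zeta(r)$ for all $r\ge0$.

The numbers $a_v=J_{iv}(W(v,j)+W(i,j))$ sum to at most $3KW(i,j)$. Therefore
$$\sum_va_v(1+r_v)\le W(i,j)\Big(\lambda+c_*\sum_v\zeta(r_v)\Big).$$
Since $u(x^{v\pm})\le(1+r_v)u(x)$, it follows that $e^{\lambda t}W(i,j)u(x)$ is a supersolution of (4). The sum of these supersolutions over $j$ dominates $Q$ at time $0$, and hence at all times. ∎

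## 3. A monotone flow

For $\eta\in\mathbb R$, let $\pi_\eta\propto e^{\eta M}\pi$. Then $\partial_\eta\pi_\eta(g)=\operatorname{Cov}_{\pi_\eta}(M,g)$.

**Lemma 7.** *There are numbers $\theta_\eta(x,j)$, indexed by edges and continuous in $\eta$, such that for every $g$,*
$$\partial_\eta\pi_\eta(g)=\sum_{(x,j)}\theta_\eta(x,j)\nabla_jg(x),\qquad 0\le\theta_\eta(x,j)\le C\min\{\pi_\eta(x),\pi_\eta(x^{j+})\}.$$

*Proof.* We use Eldan's stochastic localization (see [CE]; compare [BD]). The matrix $J'=J+KI$ is positive semidefinite and entrywise nonnegative. Let $\sigma^*\sim\pi_\eta$, and let $Y_s-sJ'\sigma^*$ be an independent Brownian motion with covariance $J'$. The conditional law of $\sigma^*$ given $(Y_u)_{u\le s}$ is
$$\mu_s(x)\propto\pi_\eta(x)\exp\big(Y_s\cdot x-\tfrac s2x^\top J'x\big).$$
For $s\le1$ this is an Ising measure with couplings $(1-s)J$. In particular $\mu_1$ is a product measure, and $\mathbb E\mu_1=\pi_\eta$. By [DSS] and Griffiths' inequality, the covariance matrix $\Sigma_s$ of $\mu_s$ is nonnegative and satisfies $\|\Sigma_s\|\le K$.

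The martingales $\mu_s(f)$ and $\mu_s(g)$ have covariation rate $\operatorname{Cov}_{\mu_s}(f,\sigma)J'\operatorname{Cov}_{\mu_s}(\sigma,g)$. So the vector $z_s=\operatorname{Cov}_{\mu_s}(\sigma,g)$ has drift $-\Sigma_sJ'z_s$.

Solve $\dot w_s=J'\Sigma_sw_s$ with $w_0=(1,\dots,1)$. The entries of $w_1$ lie in $[1,e^{2K^2}]$, and $w_s\cdot z_s$ is a bounded martingale. Thus $\operatorname{Cov}_{\pi_\eta}(M,g)=\mathbb E[w_1\cdot z_1]$. As $\mu_1$ is a product measure, this is the required identity, with
$$\theta_\eta(x,j)=2\,\mathbb E\big[w_1(j)\,\mu_1(x)\,\mu_1(\sigma_j=1)\big].$$
The upper bound follows from $\mu_1(x)\mu_1(\sigma_j=1)=\mu_1(x^{j+})\mu_1(\sigma_j=-1)$. Continuity in $\eta$ follows from the construction by bounded convergence. ∎

In particular,
$$\operatorname{Cov}_{\pi_\eta}(M,g)\le C\sum_j\pi_\eta(\nabla_jg)\qquad\text{for increasing }g.\tag{5}$$
An inequality of this type for the random-cluster model, with a constant of order $n$, is used in [FGZ].

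Let $X_t^\pm=\Phi_t(\pm\mathbf 1)$, and define the *disagreement set*
$$B_t=\{v:X_t^+(v)\ne X_t^-(v)\}.$$
Outside $B_t$, the configuration $\Phi_t(x)$ does not depend on $x$. Also let $\Gamma_t(i,j)=\operatorname{Cov}_\pi(\sigma_i,P_t\sigma_j)$, a symmetric nonnegative matrix.

**Lemma 8.** *There is $\alpha=\alpha(K)\in(0,1]$ such that:*

*(a) $\|\Gamma_t\|\le Ke^{-\alpha t}$;*

*(b) $\mathbb P(v\in B_t)\le Ce^{-\alpha t}$;*

*(c) if $t\ge1$, $\eta\in\mathbb R$, and $f\ge0$ depends on at most $e^{\alpha t}$ spins, then $\pi_\eta P_tf\le C\pi(f)$.*

*Proof.* (a) The function $g=P_t\sigma_j$ is increasing. By (5),
$$\partial_t\operatorname{Cov}_\pi(M,g)=-\mathcal E(M,g)\le-c\operatorname{Cov}_\pi(M,g).$$
The initial value is at most $K$, by [DSS].

(b) Independently for each site, with probability at least $c$, there is an update before time $1$ and the last one has $(s_1,R_1)=(-1,\emptyset)$. Hence $P_1(\mathbf 1,\cdot)$ is stochastically dominated by $\pi_{\eta_0}$, for some $\eta_0=\eta_0(K)$.

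Let $p_j^\eta$ be the update probabilities of $\pi_\eta$. For $0\le\eta\le\eta_0$ and increasing $g$, stationarity of $\pi_\eta$ for its own dynamics and (5) give
$$\pi_\eta(Lg)=-\sum_j\pi_\eta\big[(p_j^\eta-p_j)\nabla_jg\big]\le-\alpha\eta\,\partial_\eta\pi_\eta(g),$$
if $\alpha$ is small enough. With $\eta(s)=\eta_0e^{-\alpha s}$, the function $s\mapsto\pi_{\eta(s)}(P_{t-s}g)$ is therefore nondecreasing. So, in the stochastic order,
$$P_t(\mathbf 1,\cdot)\preceq\pi_{\eta(t-1)}\qquad(t\ge1).\tag{6}$$
Symmetrically, $P_t(-\mathbf 1,\cdot)\succeq\pi_{-\eta(t-1)}$. Since $\partial_\eta\pi_\eta(\sigma_v)\le K$, (b) follows.

(c) By symmetry, take $\eta\ge0$. Let $f$ depend only on the spins in $A$. By reversibility and monotonicity, $\pi_\eta P_t$ has an increasing density with respect to $\pi$. By FKG, the density of its marginal on $A$ is also increasing, so it is largest at the all-plus configuration. By (6), this largest value is at most
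$$\pi_{\eta(t-1)}(\sigma_A\equiv1)\big/\pi(\sigma_A\equiv1).$$
Lemma 7 gives $\partial_\eta\log\pi_\eta(\sigma_A\equiv1)\le C|A|$. The ratio is thus at most $\exp(C|A|e^{-\alpha t})\le C$. ∎

**Lemma 9.** *For all weights $\varphi\ge0$,*
$$\mathbb E\,d_\varphi(X_t^-,X_t^+)\le Ce^{Ct}\sum_j\sup_{\eta}\big(\pi_\eta P_t(\varphi_j^2)\big)^{1/2}.$$

*Proof.* Lemma 7 gives
$$\sum_x\theta_\eta(x,i)\le C\min_\pm\pi_\eta(\sigma_i=\pm1)\le Ce^{-2|\eta|}.$$
So $\Theta=\int_{\mathbb R}\theta_\eta\,d\eta$ is finite, and $g(\mathbf 1)-g(-\mathbf 1)=\sum\Theta(x,i)\nabla_ig(x)$ for every $g$. Thus $\Theta$ is a nonnegative unit flow from $-\mathbf 1$ to $\mathbf 1$ in an acyclic graph. It is therefore a mixture of increasing paths.

Apply $\Phi_t$ to these paths. By the triangle inequality,
$$\mathbb E\,d_\varphi(X_t^-,X_t^+)\le\sum_{(x,i)}\Theta(x,i)\,\mathbb E\,d_\varphi\big(\Phi_t(x),\Phi_t(x^{i+})\big).$$
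Now use Lemma 6 with $q=2$. By Cauchy–Schwarz and the bound $\theta_\eta(x,i)\le C\pi_\eta(x)$,
$$\sum_x\theta_\eta(x,i)\big(P_t(\varphi_j^2)(x)\big)^{1/2}\le Ce^{-|\eta|}\big(\pi_\eta P_t(\varphi_j^2)\big)^{1/2}.$$
Integrate over $\eta$ and use $\|W\|\le2$. ∎

## 4. The disagreement set is sparse

Define the influence of $i$ on $v$ by
$$G^T_{vi}(x)=\mathbb P\big(\Phi_T(x^{i-})_v\ne\Phi_T(x^{i+})_v\big)=\tfrac12\nabla_iP_T\sigma_v(x).$$
For increasing $F$, conditioning on the spins other than $i$ and using FKG gives $\operatorname{Cov}_\pi(\sigma_i,F)\ge c\,\pi(\nabla_iF)$. Together with the definition of the cone, this yields
$$\|G^T_{vi}\|_1\le C\,\Gamma_T(v,i),\qquad \|G^T_{vi}\|_\infty\le H_{T,0}(v,i).\tag{7}$$

**Lemma 10.** *For every $p<\infty$, the matrix $(\|G^T_{vi}\|_p)_{v,i}$ has norm at most $C_pe^{-\alpha T/2}$.*

*Proof.* Fix $q>1$ so close to $1$ that $\vartheta=q^{-2}$ satisfies $\vartheta\alpha-(1-\vartheta)\kappa\ge\alpha/2$. We have $\|G\|_{q^2}\le\|G\|_1^\vartheta\|G\|_\infty^{1-\vartheta}$. Hölder's inequality on rows and columns, together with (7) and Lemmas 4 and 8(a), proves the claim for $p\le q^2$.

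For larger $p$, choose $\tau$ such that $\|P_\tau f\|_{p/q}\le\|f\|_q$. Take $\varphi_j=G^T_{vj}$. These weights telescope along increasing paths, so
$$G^{T+\tau}_{vi}(x)=\mathbb E\,d_\varphi\big(\Phi_\tau(x^{i-}),\Phi_\tau(x^{i+})\big).$$
Since $\pi(x)\le C\pi(x^{i-})$, Lemma 6 and hypercontractivity give
$$\|G^{T+\tau}_{vi}\|_p\le C_p\sum_jW(i,j)\,\|G^T_{vj}\|_{q^2}.$$
This proves the claim for times at least $\tau$. For smaller times, use (7). ∎

For $a\in[0,1]^V$, viewed as a row vector, write $a(B)=\sum_{v\in B}a_v$.

**Proposition 11.** *For every integer $k\ge2$, every $\varepsilon>0$, and all $t\ge0$ and $a\in[0,1]^V$,*
$$\|a(B_t)\|_k\le C_{k,\varepsilon}\big(e^{\varepsilon t}+e^{-\alpha t/16}a(V)\big).$$

*Proof.* Choose an integer $m=m(K,k,\varepsilon)$ such that $T=t/(2m)$ satisfies
$$(k\kappa+1)T\le\varepsilon t,\qquad \kappa T\le\alpha t/4.$$
A large integer $p=p(K,k,m)$ is chosen below. Since $a(B_t)\le a(V)$, we may assume that $t$ is large in terms of all these parameters. Fix $u\in[t/2,t-T]$, and let $\mathcal F_u$ be generated by the updates up to time $u$.

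*Step 1: a linear bound on the conditional mean.* Put $U(v,j)=e^{\alpha T/4}\|G^T_{vj}\|_p$. By Lemma 10, $\|U\|\le C_pe^{-\alpha T/4}$.

Fix $v$. The probability $\mathbb P(v\in B_{u+T}\mid\mathcal F_u)$ equals the sum of $G^T_{vj}(x)$ over the edges $(x,j)$ of any increasing path from $X_u^-$ to $X_u^+$. Such a path uses each direction $j\in B_u$ exactly once. Therefore
$$\mathbb P(v\in B_{u+T}\mid\mathcal F_u)\le\sum_{j\in B_u}U(v,j)+\Delta_v,\tag{8}$$
where $\Delta_v=d_\varphi(X_u^-,X_u^+)\in[0,1]$ and $\varphi_j=(G^T_{vj}-U(v,j))_+$.

*Step 2: the error is negligible.* Let $\Lambda=e^{\alpha t/2}/p$. Define $G'_j$ as $G^T_{vj}$ was defined, with the extra requirement $|\mathcal C_T(v)|\le\Lambda$ in the event.

Using $p$ independent copies of the updates, $(G_j')^p$ is an average of nonnegative functions, each depending on at most $p\Lambda\le e^{\alpha u}$ spins. For $\nu=\pi_\eta P_u$, Lemma 8(c) therefore gives
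$$\nu\big((G'_j)^p\big)\le Ce^{-p\alpha T/4}\,U(v,j)^p.$$
If $U(v,j)=0$, then $\varphi_j=0$. Otherwise, use $(G_j'-U(v,j))_+^2\le(G_j')^p/U(v,j)^{p-2}$ to get
$$\nu(\varphi_j^2)^{1/2}\le Ce^{-p\alpha T/8}\,U(v,j)+\mathbb P\big(j\in\mathcal C_T(v),\ |\mathcal C_T(v)|>\Lambda\big).$$
Sum over $j$ and apply Lemmas 9 and 4. For every $l\ge1$,
$$\mathbb E\Delta_v\le C_{p,l}\,e^{Ct}\big(e^{-p\alpha t/(16m)}+e^{-(l-1)\alpha t/4}\big),$$
where the constant in $e^{Ct}$ depends only on $K$. Choose $p$ and $l$ so large that this is at most $e^{-kt}$ for large $t$. Then $\|\Delta_v\|_k\le e^{-t}$.

*Step 3: iteration.* Conditionally on $\mathcal F_u$, the variables $\xi_v=a_v\mathbf 1_{\{v\in B_{u+T}\}}$ are $v$-local for the interval $(u,u+T]$. They vanish unless the cone of $v$ meets $B_u$, and $\sum_{w\sim v}\xi_w\le N_v$. The sum over $v$ in (3) is thus at most $(aH_{T,k-1})(B_u)$.

Apply (3), (8), and the inequality $z^{1/k}\le\delta z+1/\delta$ with $\delta=e^{-(k\kappa+1)T}$. We obtain
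$$\|a(B_{u+T})\|_k\le\|a'(B_u)\|_k+2^ke^{-t}a(V)+2e^{\varepsilon t},\qquad a'=a\,\big(2^kU+2\delta H_{T,k-1}\big).$$
For large $t$, the last matrix has norm at most $e^{-\alpha T/8}$. So $a'\in[0,1]^V$ and $a'(V)\le e^{-\alpha T/8}a(V)$. Iterate $m$ times, from time $t$ down to time $t/2$, and finally use $B_{t/2}\subseteq V$. ∎

## 5. Update supports are subcritical

Following Lubetzky and Sly [LS1], let the *update support* $S_t(v)$ be the set of coordinates on which the function $x\mapsto\Phi_t(x)_v$ actually depends. Put $\mathcal S_t(v,i)=\mathbb P(i\in S_t(v))$.

**Proposition 12.** $\|\mathcal S_t\|\le Ce^{-ct}$.

*Proof.* **Row sums.** Let $T=t/m$. For $0\le l<m$, put
$$Z_l=\max\big\{|B_{lT}\cap\mathcal C_{lT,(l+1)T}(w)|:\ w\in\mathcal C_{(l+1)T,t}(v)\big\}.$$
Define $A_m=\{v\}$ and $A_l=\bigcup_{w\in A_{l+1}}\big(B_{lT}\cap\mathcal C_{lT,(l+1)T}(w)\big)$, so that $A_l\subseteq\mathcal C_{lT,t}(v)$.

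The spins of $\Phi_{lT}(x)$ outside $B_{lT}$ do not depend on $x$. By downward induction, for fixed updates, $\Phi_t(x)_v$ is a function of the spins of $\Phi_{lT}(x)$ in $A_l$. Hence
$$|S_t(v)|\le|A_0|\le\prod_{l<m}Z_l.$$

The three random sets in the definition of $Z_l$ depend on disjoint time intervals, so they are independent. Bound the maximum of the $k$th powers by their sum. Proposition 11 and Lemma 4 give
$$\|Z_l\|_k\le C_{k,\varepsilon}\,e^{\kappa t/k}\big(e^{\varepsilon t}+e^{(\kappa-\alpha l/16)T}\big).$$
We have $\sum_{l\ge0}(\kappa-\alpha l/16)_+\le C$. So for $k\ge2m$, Hölder's inequality yields
$$\big\||S_t(v)|\big\|_2\le C_{k,\varepsilon,m}\exp\Big(t\Big(\frac{m\kappa}{k}+m\varepsilon+\frac Cm\Big)\Big).$$
Choose $m$, and then $k$ and $\varepsilon$, so that the exponent is at most $\alpha t/4$. Since $S_t(v)$ is empty unless $v\in B_t$, Cauchy–Schwarz and Lemma 8(b) give
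$$\mathbb E|S_t(v)|\le Ce^{-\alpha t/4}.\tag{9}$$

**Column sums.** If $j\in S_t(v)$, some assignment of spins on $S_t(v)$ makes $j$ pivotal. An independent sample from $\pi$ agrees with this assignment with probability at least $c_*^{|S_t(v)|}$. So by (7), for every $\Lambda$,
$$\mathbb P\big(j\in S_t(v),\ |S_t(v)|\le\Lambda\big)\le C_\Lambda\,\Gamma_t(v,j).\tag{10}$$

Fix an integer $p\ge2$ with $p\alpha/4>\kappa$. Let $T$ now be a large constant, and put
$$D_l(v,j)=\mathbb E\big[|S_{lT}(v)|^p;\ j\in S_{lT}(v)\big].$$
Prepend an independent block of updates of duration $T$, with supports $S'(w)$ and cones $\mathcal C(w)$. A support $S$ is then replaced by a subset of $S^+=\bigcup_{w\in S}S'(w)$.

For fixed $S$, let $Y=\sum_{w\in S}|S'(w)|$. By (3), (9) and Lemma 4,
$$\mathbb EY^p\le C_pe^{-p\alpha T/4}|S|^p+C_{p,T}|S|\le C_p'e^{-p\alpha T/4}|S|^p+C'_{p,T}.$$
For $j\in S$, Lemma 5 gives $|S^+|\le Y'+N_j$, where $Y'$ is a copy of $Y$ independent of $\mathcal C(j)$. Therefore
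$$\mathbb E\big[|S^+|^p;\ i\in\mathcal C(j)\big]\le C_pe^{-p\alpha T/4}|S|^pH_{T,0}(j,i)+C_{p,T}H_{T,p}(j,i).$$
Sum over $j\in S$ and average over $S$. Entrywise,
$$D_{l+1}\le C_pe^{-p\alpha T/4}D_lH_{T,0}+C_{p,T}\,\mathcal S_{lT}H_{T,p}.$$
By Lemma 4 and the choice of $p$, we can fix $T$ such that the first term has norm at most $\frac14\|D_l\|$. By (10), $\mathcal S_{lT}\le\Lambda^{-p}D_l+C_\Lambda\Gamma_{lT}$. Taking $\Lambda$ large, we get
$$\|D_{l+1}\|\le\tfrac12\|D_l\|+Ce^{-\alpha lT}.$$
Since $D_0=I$, it follows that $\|\mathcal S_{lT}\|\le\|D_l\|\le Ce^{-cl}$. For intermediate times, use $\mathcal S_{lT+s}\le\mathcal S_{lT}H_{s,0}$. ∎

**Remark.** Proposition 12 gives $2e^{-t}\le\nabla_iP_tM\le Ce^{-ct}$ at every configuration; the lower bound comes from the event that $i$ is not updated. So $f=\int_0^\infty e^{ct/2}P_t(M-\pi M)\,dt$ has gradients bounded above and below, and $\nabla_iLf\le-\frac c2\nabla_if$. The path metric that [S] associates with $f$ thus has curvature at least $c/2$ and is equivalent to the Hamming metric, uniformly in $n$.

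## 6. Proof of Theorem 1

The gradient bound is in the spirit of the revealment inequality of Schramm and Steif [SS]. It rests on a localized smoothing estimate.

**Lemma 13.** *Suppose that $|F|\le1$ and that $F$ depends only on the spins in $S$. For each $x$ there are $w_j\ge0$ with $\sum_jw_j^2\le C$ and*
$$|\nabla_iP_1F(x)|\le C\sum_{j\in S}W(i,j)\,w_j\qquad\text{for all }i.$$

*Proof.* Let $(X_s)$ be the dynamics started at $x$, and let $f_s=P_{1-s}F$. Put $g_i(s)=\|\nabla_if_s(X_s)\|_2$ and $w_j^2=\int_0^1g_j(s)^2ds$. By (1), $\sum_jw_j^2\le1/c_*$.

For $u=\nabla_if_s$, the discrete product rule gives
$$|\nabla_iLf_s-Lu+u|\le\sum_vJ_{iv}\big(|\nabla_vu|+|\nabla_vf_s|\big).$$
Also $L(u^2)-2uLu\ge c_*|\nabla u|^2$. This absorbs the terms $2J_{iv}|u||\nabla_vu|$ at the cost of $Cu^2$. Hence
$$(g_i^2)'=\mathbb E\big[\big(L(u^2)-2u\nabla_iLf_s\big)(X_s)\big]\ge-Cg_i^2-2g_i\sum_vJ_{iv}g_v.$$
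Each $g_i^2$ is analytic. So $g$ is absolutely continuous, and $-g'\le(CI+J)g$ almost everywhere.

Let $\tilde g_i=(1-s)g_i$ for $i\in S$, and $\tilde g_i=g_i$ otherwise. Then $\tilde g(1)=0$, $\tilde g(0)=g(0)$, and
$$-\tilde g'\le(CI+J)\tilde g+\big((C+1)I+J\big)(\mathbf 1_Sg).$$
Integrate this system, using $J^k\le(2K)^kW$. This gives $g(0)\le CW\int_0^1\mathbf 1_Sg(s)\,ds$, and the lemma follows. ∎

**Proof of (a).** Let $|f|\le1$ and $F=f\circ\Phi_t$, so that $P_{t+1}f=\mathbb E[P_1F]$. The random function $F$ depends only on the spins in $S=\bigcup_vS_t(v)$. By the column bound in Proposition 12, $\mathbb P(j\in S)\le Ce^{-ct}$ for every $j$. Lemma 13, the bound $\|W\|\le2$ and Cauchy–Schwarz give
$$|\nabla P_{t+1}f|^2(x)\le C\sum_j\big(\mathbb E[w_j;\,j\in S]\big)^2\le C\max_j\mathbb P(j\in S)\ \mathbb E\sum_jw_j^2\le Ce^{-ct}.$$

**Proof of (b).** We use the overlap argument of [PS]. Let $\mu=P_s(x,\cdot)$ and $g=P_rf$, where $|f|\le1$ and $r\ge1$. By (1) and (a), $\operatorname{Var}_\mu g\le Ce^{-cr}$, uniformly in $s$. Letting $s\to\infty$ gives the same bound for $\operatorname{Var}_\pi g$.

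Take $s=t_x(1-\varepsilon)$, so that the measure $\mu\wedge\pi$ has mass at least $\varepsilon$. Integrate the inequality $(\mu g-\pi g)^2\le2(g-\mu g)^2+2(g-\pi g)^2$ against this measure. We get
$$\varepsilon\,(\mu g-\pi g)^2\le Ce^{-cr}.$$
Thus $\|P_{s+r}(x,\cdot)-\pi\|_{\rm TV}\le\varepsilon$ for $r=C\log(1/\varepsilon)$.

**Proof of (c).** The upper bound follows from $\mathbb E|B_t|\le Cne^{-\alpha t}$.

For the lower bound, couple $X_t^+$ monotonically with a stationary chain and consider the sites not yet updated. This gives $\mathbb EM(X_t^+)-\pi M\ge cne^{-t}$. We have $\operatorname{Var}_\pi M\le Kn$. Since $|\nabla_jP_sM|\le2\|H_{s,0}\|$, identity (1) gives $\operatorname{Var}M(X_t^+)\le Cne^{Ct}$. Chebyshev's inequality now yields $t_{\rm mix}\ge c\log n-C$. ∎

## 7. Proof of Theorem 2

By Theorem 1, condition 3 implies conditions 1 and 4, and cutoff. Condition 4 implies condition 2: let $\varepsilon\to0$ in the standard bound $t_{\rm mix}(\varepsilon)\ge t_{\rm rel}\log\frac1{2\varepsilon}$.

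Put $b=\sum_jJ_{vj}$ and $r=\pi(c_v)\le\frac12$. Neither depends on $v$. We have $\operatorname{Var}_\pi M=n\chi$ and $\mathcal E(M,M)=2nr$.

The logarithm of the partition function is at least $nb/2$. It also equals the entropy of $\pi$, which is at most $n\log2$, plus $\frac n2\pi(\sigma_v(J\sigma)_v)$. Hence the nonnegative variable $b-\sigma_v(J\sigma)_v$ has mean at most $2\log2$. Since $c_v=(1+e^{2\sigma_v(J\sigma)_v})^{-1}$, Markov's inequality gives $r\le e^{-b}+4(\log2)/b\le4/b$. Therefore
$$t_{\rm rel}\ge\frac{\chi}{2r}\ge\chi\max\{1,b/8\}.\tag{11}$$
So condition 2 implies condition 3.

It remains to show that condition 1 implies condition 3. Assume $t_{\rm mix}\le A\log n$, and put $t=\lceil A\log n\rceil+1$. Then $t_{\rm rel}=O(\log n)$, and by (11) also $\chi,b=O(\log n)$.

### 7.1 The total coupling is bounded

Suppose $b\to\infty$ along a subsequence, so that $r\to0$. We adapt an argument of Ding and Peres [DP].

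By averaging over a uniformly random subset, there is $F\subseteq V$ of size $m=\lfloor n^{1/10}\rfloor$ with
$$\sum_{u\ne v\in F}\sum_jJ_{vj}\langle\sigma_j\sigma_u\rangle\le\frac{m^2b\chi}{n-1}\le n^{-1/2}.$$
Let $E_F=\pi(\cdot\mid\sigma_F)$. On functions of $\sigma_F$, the operator $L_F=E_FLE_F$ generates a spin system with flip rates $\bar c_v=E_Fc_v$.

By symmetry, $\pi(c_v\mid\sigma_v)=r$. Also $|\nabla_jc_v|\le J_{vj}$ for $j\ne v$. Change the pinned spins in $F\setminus\{v\}$ one at a time. Monotone coupling and [DSS] then give $|\bar c_v-r|\le n^{-1/2}$.

So up to time $t$, with probability $1-o(1)$, the $L_F$-chain can be coupled with $m$ independent spins flipping at rate $r$. From the all-plus state, their sum has mean $me^{-2rt}=m^{1-o(1)}$ and variance at most $m$.

The operators $E_F$ and $P_s$ are self-adjoint and preserve increasing functions. For increasing $f,g$, FKG for the conditional measures gives $\pi(fg)\ge\pi(fE_Fg)$. Inserting projections one at a time, for increasing functions $f,g$ of $\sigma_F$,
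$$\pi(fP_tg)\ge\pi\big(f(E_FP_{t/k})^kg\big)\xrightarrow[k\to\infty]{}\pi\big(fe^{tL_F}g\big).$$
Taking $f=\mathbf 1_{\{\sigma_F\equiv1\}}$ gives $P_tg(\mathbf 1)\ge e^{tL_F}g(\mathbf 1)$.

Hence $\sum_{v\in F}X_t^+(v)\ge m^{3/4}$ with probability $1-o(1)$. Under $\pi$, this sum has mean $0$ and variance at most $m\chi$. This contradicts $t\ge t_{\rm mix}$.

### 7.2 The susceptibility is bounded

Now $b$ is bounded, so Lemma 4 applies and the flip rates are bounded below. Constants may depend on $A$ and on the bound for $b$.

Suppose $\chi\to\infty$ along a subsequence. The spectral measure of $M$ for $-L$ has mass $n\chi$ and first moment at most $n$. At least half of its mass therefore lies in $[1/t_{\rm rel},2/\chi]$, and so
$$\mathcal E(M,P_tM)\ge\frac{n\chi}{2t_{\rm rel}}e^{-2t/\chi}=n^{1-o(1)}.\tag{12}$$
We will show that a weak field, applied during the first unit of time, is still detectable at time $t$.

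*Local approximations of $P_kM$.* Put
$$|f|_*=\max_i\Big(\|\nabla_if\|_\infty+\sum_j\|\nabla_i\nabla_jf\|_\infty\Big).$$
Since $|\nabla_i\nabla_jP_s\sigma_v|\le4\,\mathbb P(i,j\in\mathcal C_s(v))$, Lemma 4 gives $|P_sM|_*\le Ce^{2\kappa s}$.

Let $\mathsf T_l$ be the Chebyshev polynomials and $(\mathsf Z_k)$ a simple random walk. We use Carne's identity $z^k=\mathbb E\,\mathsf T_{|\mathsf Z_k|}(z)$ [C]. Define
$$q_k(z)=\mathbb E\big[\mathsf T_{|\mathsf Z_k|}(z);\ |\mathsf Z_k|\le d\big],\qquad \psi_k=q_k(P_1)M\qquad(0\le k\le t).$$
The polynomial $q_k$ has degree at most $d$, and its coefficients have absolute sum at most $3^d$. On $[-1,1]$ it satisfies $|q_k|\le1$ and $|q_k(z)-z^k|\le2e^{-d^2/(2t)}$.

Take $d=\lfloor\varepsilon\log n\rfloor$, with $\varepsilon$ a small constant. Then $\psi_0=M$, and for some fixed $\delta\in(0,\frac1{200}]$ and all large $n$,
$$|P_s\psi_k|_*\le n^{1/20}\quad(0\le s\le1),\qquad \sup_{|z|\le1}|q_k(z)-z^k|\le n^{-10\delta}.\tag{13}$$

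*Concentration.* Let $p$ be the power of two in $[n^{2\delta},2n^{2\delta})$. For centered $f$ and $l\ge4$, the Poincaré inequality applied to $|f|^{l/2}$ gives, as in [AS],
$$\|f\|_l^2\le\|f\|_{l/2}^2+l^2\,t_{\rm rel}\,\big\||\nabla f|\big\|_l^2.$$
Summing over dyadic $l$, and using the Poincaré inequality for $\|f\|_2$,
$$\|f-\pi f\|_p\le Cp\sqrt{\log n}\ \big\||\nabla f|\big\|_p.\tag{14}$$
In particular, for large $n$,
$$\max_j\|\nabla_ju\|_\infty\le Cn^{1/10}\quad\Longrightarrow\quad\|u-\pi u\|_p\le n^{2/3}.\tag{15}$$
If $|f|_*\le2n^{1/20}$, then (15) applies to $u=|\nabla f|^2$ and gives
$$\big\||\nabla f|^2\big\|_p\le C\mathcal E(f,f)+n^{2/3}.\tag{16}$$
The residual $e_k=P_1\psi_k-\psi_{k+1}$ is centered. By (13) and the spectral theorem, $\mathcal E(e_k,e_k)\le Cn^{1-20\delta}$. So (14) and (16) give $\|e_k\|_p\le\sqrt n$.

*The perturbed process.* Start from $X_0\sim\pi$. During $[0,1]$, run the dynamics $L^\eta$ with uniform field $\eta=n^{-1/2+\delta}$. Afterwards, run $L$.

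The rates change by factors $1+O(\eta)$ for one unit of time. So the density of this path law with respect to the stationary one has second moment at most $e^{Cn\eta^2}\le e^{Cp}$. Interpolating with its first moment, its $L^{p/(p-1)}$ norm is at most $C$. Hence
$$\mathbb E|f(X_s)|\le C\|f\|_p\qquad\text{for all }f\text{ and }s.\tag{17}$$

Telescoping gives
$$M(X_t)=\psi_t(X_0)+\sum_{k<t}e_k(X_{t-k-1})+\sum_{k<t}\big[\psi_k(X_{t-k})-P_1\psi_k(X_{t-k-1})\big].$$
The first term has $L^2$ norm at most $\sqrt{n\chi}$. The first sum has $L^1$ norm at most $Ct\sqrt n$.

By Dynkin's formula, the second sum is a martingale term plus the drift
$$D=\int_0^1\big((L^\eta-L)f_s\big)(X_s)\,ds,\qquad f_s=P_{1-s}\psi_{t-1}.$$
Since $\mathcal E(P_s\psi_k,P_s\psi_k)\le n$, (16) and (17) bound the variance of the martingale term by $Ctn$. Thus $\mathbb E|M(X_t)-D|\le n^{1/2+o(1)}$.

Finally,
$$(L^\eta-L)f_s=\eta u_s+O(\eta^2n^{21/20}),\qquad u_s=\sum_j2p_j(1-p_j)\nabla_jf_s.$$
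By (12) and (13),
$$\pi u_s=\mathcal E(M,f_s)\ge\mathcal E(M,P_tM)-n^{1-10\delta}\ge n^{1-o(1)}.$$
By (13), (15) and (17), $\mathbb E|u_s(X_s)-\pi u_s|\le Cn^{2/3}$. It follows that $M(X_t)\ge n^{1/2+\delta/2}$ with probability $1-o(1)$.

Under $\pi$, this event has probability at most $\chi n^{-\delta}=o(1)$. But $X_t$ is obtained from $X_1$ by running the unperturbed dynamics for time $t-1\ge t_{\rm mix}$, a contradiction. Hence $\chi$ is bounded, and Theorem 2 is proved. ∎

## References

[AS] S. Aida, D. Stroock, *Moment estimates derived from Poincaré and logarithmic Sobolev inequalities*, Math. Res. Lett. (1994).

[BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. (2024), Theorem 1.1; arXiv:2202.02301.

[C] T. K. Carne, *A transmutation formula for Markov chains*, Bull. Sci. Math. (1985).

[CE] Y. Chen, R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, FOCS (2022).

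[CS] G.-Y. Chen, L. Saloff-Coste, *Comparison of cutoffs between lazy walks and Markovian semigroups*, J. Appl. Probab. (2013).

[DP] J. Ding, Y. Peres, *Mixing time for the Ising model: a uniform lower bound for all graphs*, Ann. Inst. H. Poincaré Probab. Statist. (2011); arXiv:0909.5162.

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields (2023), Theorem 1.1 and Corollary 1.3; arXiv:2107.09243.

[DT] H. Duminil-Copin, V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model*, Comm. Math. Phys. (2016).

[F] M. E. Fisher, *Critical temperatures of anisotropic Ising lattices. II. General upper bounds*, Phys. Rev. (1967).

[FGZ] W. Feng, H. Guo, Y. Zhang, *An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models*, arXiv:2609.26197.

[GŁR] F. Gonçalves, K. Łatuszyński, G. Roberts, *Barker's algorithm for Bayesian inference with intractable likelihoods*, Braz. J. Probab. Stat. (2017).

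[LLP] D. Levin, M. Luczak, Y. Peres, *Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability*, Probab. Theory Related Fields (2010); arXiv:0712.0790.

[LS1] E. Lubetzky, A. Sly, *Cutoff for the Ising model on the lattice*, Invent. Math. (2013).

[LS2] E. Lubetzky, A. Sly, *Cutoff for general spin systems with arbitrary boundary conditions*, Comm. Pure Appl. Math. (2014); arXiv:1202.4246.

[LS3] E. Lubetzky, A. Sly, *Information percolation and cutoff for the stochastic Ising model*, J. Amer. Math. Soc. (2016).

[LS4] E. Lubetzky, A. Sly, *Universality of cutoff for the Ising model*, Ann. Probab. (2017); arXiv:1407.1761.

[MS] E. Mossel, A. Sly, *Exact thresholds for Ising–Gibbs samplers on general graphs*, Ann. Probab. (2013).

[PS] F. Pedrotti, J. Salez, *The local product condition implies cutoff*, arXiv:2607.05345.

[S] J. Salez, *Spectral gap and curvature of monotone Markov chains*, arXiv preprint (2023).

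[SS] O. Schramm, J. Steif, *Quantitative noise sensitivity and exceptional times for percolation*, Ann. of Math. (2010).
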